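\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\wt}{wt}
\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\title{Optimal dimension expanders from differential degree bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct dimension expanders with exactly optimal parameters. For all $d,m,n$, over any field with more than $d(m+n)$ elements, we give $d$ explicit maps $F^m\to F^n$ such that a subspace of dimension $u$ whose images span a space of dimension $v$ satisfies $(du-v)(n-v)\le u(m-u)$. Over the algebraic closure, no tuple expands better for any $u$. In the square case, small subspaces expand by a factor $d-1-\varepsilon$ for every $d\ge3$, and we attain the sharp constant that Reineke obtained nonconstructively. In characteristic zero the square matrices are the $n$th powers of the companion matrices of $(t-i)^n$. The proof bounds the degree of an exterior vector moved by a connection and compares it with a count of forced zeros.

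The same comparison gives an explicit integer representation of every quiver, in every dimension vector, with exactly the generic subdimension vectors. It also gives explicit alternating forms meeting the Buhler--Gupta--Harris bound, and hence, for $p>2N$, explicit groups of order $p^N$ with no abelian subgroup of order above $p^{\sqrt{8N}}$.
\end{abstract}

\section{Introduction}
Generic matrices expand subspaces as well as any matrices can, but the proof of this fact produces no example. A \emph{dimension expander} of degree $d$ is a tuple of maps $A_1,\ldots,A_d$ on $F^n$ such that $A_1U+\cdots+A_dU$ is larger than $U$ by a fixed factor whenever $\dim U$ is at most a fixed fraction of $n$. Barak, Impagliazzo, Shpilka and Wigderson asked for explicit ones \cite{BISW}. Reineke later found the best possible factor for every degree, using general representations of quivers \cite{R1}. Can a tuple that is written down in polynomial time attain it?

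We give such a tuple, in characteristic zero and over every field of size larger than $2dn$. It is optimal for every degree and every subspace dimension at once, and it extends to rectangular maps. The strongest earlier construction that we know is due to Guruswami, Resch and Xing \cite{GRX}. It expands by $(1-\varepsilon)d$ over large finite fields, for $d$ large in terms of $\varepsilon$. It uses extension fields, and so does not apply over $\mathbb C$.

Our degree bound resembles one of Lu \cite{Lu}. When a subspace is carried along by a connection with residue $B$, the degree of its primitive exterior vector is bounded by the spectral diameter of the additive action of $B$ on the exterior power. Lu scales $B$ until this diameter is below one, and concludes that the subspace is constant. We leave the diameter large and compute it exactly. Take for $B$ the degree operator on polynomials, and combine a source $U$ and a target $V$ into one space $V\oplus t^nU$. The relevant diameter is then the dimension of the variety of pairs $(U,V)$.

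The maps are chosen so that each inclusion $A_iU\subseteq V$ forces zeros in one scalar projection of the exterior vector. The number of forced zeros equals the number of equations that express the inclusion. Thus the heuristic ``no more equations than parameters'' becomes a statement about the roots of one nonzero polynomial.

Two other generic constructions become explicit in the same way. For arbitrary quivers, reduction modulo a small prime converts each arrow into forced zeros at its two ends. For alternating forms, a Pfaffian replaces the determinant. Root counting with Wronskians is classical, and Section~\ref{sec:prior} says which parts of the argument are inherited.

One case is not settled. Over a fixed small field such as $\F_2$, we obtain the optimal factor only for subspaces of dimension $O(n/\log n)$; see Appendix~\ref{sec:small}.

\section{The fixed maps}
Write $F[t]_{<n}$ for the polynomials of degree below $n$. Fix $d,m,n\ge1$ and put $N=m+n$. We use either of two choices of polynomials $P_1,\ldots,P_d$ and an operator $\theta$.
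\begin{itemize}
\item[(D)] The characteristic is zero or exceeds $\max(N,d)$. Put $P_i=(t-i)^n$ and $\theta f=tf'$.
\item[(Q)] An element $q\in F^\times$ has order at least $dN$. Put $P_i=\prod_{j=0}^{n-1}(t-q^{iN+j})$ and $(\theta f)(t)=f(qt)$.
\end{itemize}
Choice (Q) is available whenever $|F|>dN$. Fewer than $(dN)^2$ elements have order below $dN$, so a short search finds $q$. Define
\begin{equation}\label{eq:maps}
A_i:F[t]_{<m}\longrightarrow F[t]_{<n},\qquad A_if=t^nf \bmod P_i .
\end{equation}
The matrices are computed with polynomially many field operations. Under (D) their entries are integers of $O(N\log(d+1))$ bits. When $m=n$, the map $A_i$ is the $n$th power of the companion matrix of $P_i$, and is invertible. For example, (D) with $m=n=2$ gives
\[
A_i=\begin{pmatrix}-i^2&-2i^3\\ 2i&3i^2\end{pmatrix}.
\]

\begin{theorem}[Overlap inequality]\label{thm:overlap}
Let $U\subseteq F[t]_{<m}$ and $V\subseteq F[t]_{<n}$ have dimensions $u$ and $v$, and let $k_i=\dim\{f\in U:A_if\in V\}$. Then
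\begin{equation}\label{eq:overlap}
\sum_{i=1}^d k_i(n-u-v+k_i)\le u(m-u)+v(n-v).
\end{equation}
\end{theorem}

Every summand is nonnegative, since $k_i\ge u-(n-v)$.

\begin{corollary}[Expansion in every degree]\label{cor:expand}
Let $u=\dim U$ and $v=\dim(A_1U+\cdots+A_dU)$.
\begin{enumerate}
\item[(a)] One has $(du-v)(n-v)\le u(m-u)$.
\item[(b)] If $m=n$ and $du<n$, then $v\ge\bigl(d-\frac{n}{n-du}\bigr)u$.
\item[(c)] Let $m=n$ and $r=d-1\ge2$, and put $T_i=A_d^{-1}A_i$. If $u\le n/2$, then
\[
\dim(U+T_1U+\cdots+T_rU)\ge(1+\varepsilon_r)u,\qquad
\varepsilon_r=\frac{r+1-\sqrt{r^2-2r+5}}2 .
\]
\end{enumerate}
\end{corollary}

Part (b) gives the factor $d-1-\varepsilon$ for $u\le\frac{\varepsilon}{1+\varepsilon}\cdot\frac nd$. It gives the factor $d-1/\varepsilon$ for $u\le(1-\varepsilon)n/d$. The constant in (c) is Reineke's \cite{R1}.

\begin{theorem}[Optimality]\label{thm:optimal}
Let $F$ be algebraically closed. If the maps \eqref{eq:maps} send some $u$-dimensional subspace into a common $v$-dimensional subspace, then so does every $d$-tuple of linear maps $F^m\to F^n$.
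\end{theorem}

A tuple of maps is a representation of the quiver with two vertices and $d$ parallel arrows. In characteristic zero the conclusion extends to all quivers, with loops and oriented cycles allowed.

\begin{theorem}[Explicit general representations]\label{thm:quiver}
Given a finite quiver and a dimension vector $\alpha$ in unary, one can construct in deterministic polynomial time a representation $M$ by integer matrices with the following property. Over any algebraically closed field of characteristic zero, $M$ has a subrepresentation of dimension $\beta$ if and only if every representation of dimension $\alpha$ has one.
\end{theorem}

Stability in the sense of King \cite{King} depends only on the dimension vectors of subrepresentations. Hence this one $M$ is stable, or semistable, for every weight for which some representation of dimension $\alpha$ is. The same reasoning makes explicit, in characteristic zero, the expander representations of wild quivers whose existence is proved in \cite{R2}.

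\begin{theorem}[Alternating forms]\label{thm:forms}
Let the characteristic be zero or exceed $\max(2n,d)$. On $F[t]_{<n}$ consider the alternating forms
\[
\omega_a(f,g)=\int_0^a(fg'-gf')\,dt,\qquad a=1,\ldots,d.
\]
A subspace on which all of them vanish has dimension at most $(2n+d)/(d+2)$.
\end{theorem}

Buhler, Gupta and Harris \cite{BGH} proved that, for $d\ge2$ over an algebraically closed field of characteristic other than two, any $d$ alternating forms in dimension $n$ have a common isotropic subspace of dimension $\lfloor(2n+d)/(d+2)\rfloor$. The bound is therefore sharp.

\section{A moving subspace has bounded degree}
For a finite set $I$ of nonnegative integers, let $\Sigma I$ be the sum of its elements. Let $\Theta$ be an alternating $w$-linear map from a space $F[t]_{<N}$ to $F[t]$. Call it \emph{diagonal} if, for every $I=\{i_1<\cdots<i_w\}$,
\[
\Theta(t^{i_1},\ldots,t^{i_w})=c_It^{\Sigma I}\quad\text{with }c_I\in F^\times .
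\]
For a subspace $W$ of dimension $w$, write $\Theta(W)$ for the value on a basis. It is defined up to a nonzero scalar. In terms of the Pl\"ucker coordinates $\pi_I$ of $W$ in the monomial basis,
\begin{equation}\label{eq:plucker}
\Theta(W)=\sum_Ic_I\pi_It^{\Sigma I}.
\end{equation}

\begin{lemma}[Degree bound]\label{lem:degree}
If $\Theta$ is diagonal, then $\Theta(W)\ne0$. Its exponents lie in an interval $[e,e+\Delta]$ that depends only on the dimensions, as follows.
\begin{enumerate}
\item[(a)] For $W\subseteq F[t]_{<n}$, one may take $\Delta=w(n-w)$.
\item[(b)] For $W=V\oplus t^nU$, with $U,V$ as in Theorem~\ref{thm:overlap}, one may take $\Delta=u(m-u)+v(n-v)$.
\end{enumerate}
In particular, $\Theta(W)$ has at most $\Delta$ nonzero roots, counted with multiplicity.
\end{lemma}
\begin{proof}
Choose a basis of $W$ with distinct degrees, and let $I_0$ be the set of these degrees. Then $\pi_{I_0}\ne0$, and every other $I$ with $\pi_I\ne0$ has $\Sigma I<\Sigma I_0$. So the top term of \eqref{eq:plucker} does not cancel.

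The sum of $w$ distinct integers taken from $n$ consecutive ones ranges over an interval of length $w(n-w)$. This proves (a). In (b), $\pi_I\ne0$ requires $I$ to have $v$ elements in $[0,n)$ and $u$ elements in $[n,n+m)$. The two lengths add.
\end{proof}

\begin{remark}
This lemma parallels the degree bound of \cite{Lu}. Let $B t^j=jt^j$. The subspace $\{f(xt):f\in W\}$ is horizontal for $\partial_x-B/x$, and its exterior vector has coordinates $\pi_Ix^{\Sigma I}$. The numbers $\Sigma I$ are the eigenvalues of the additive exterior action of $B$, and $\Delta$ is their diameter on the summand containing that vector. The polynomial \eqref{eq:plucker} is a fixed linear projection of it. Since $B$ is diagonal, no inner product is needed.
\end{remark}

Until Section~\ref{sec:forms} we use the Krylov determinant
\begin{equation}\label{eq:krylov}
\Theta(f_1,\ldots,f_w)=\det\bigl(\theta^{r}f_c\bigr)_{0\le r<w,\;1\le c\le w}.
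\end{equation}
Under (D) or (Q), the monomials $t^j$ with $j<N$ are eigenvectors of $\theta$ with distinct eigenvalues. Hence $\Theta$ is diagonal, and $c_I$ is a Vandermonde determinant.

The nonzero elements of $W$ have exactly $w$ distinct orders of vanishing at a point $z$. Let $\wt_z(W)$ be the sum of these orders minus $\binom w2$.

\begin{lemma}[Forced zeros]\label{lem:zeros}
Let $\dim W=w$, and let $\Theta$ be given by \eqref{eq:krylov}.
\begin{enumerate}
\item[(a)] If $\theta f=tf'$, then $\ord_z\Theta(W)\ge\wt_z(W)$ for every $z$.
\item[(b)] Under (D) or (Q), suppose that $W$ contains a $k$-dimensional space of multiples of $P_i$, where $k\le m$ and $k'=n-w+k\ge0$. Then $\Theta(W)$ has at least $kk'$ roots, with multiplicity, in a set $R_i\subseteq F^\times$. The sets $R_1,\ldots,R_d$ are fixed and pairwise disjoint.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), take a basis with distinct orders at $z$. The operator $\theta^r$ lowers an order by at most $r$, and each term of the determinant uses each $r<w$ once.

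For (b) under (D), put $R_i=\{i\}$. At least $k$ of the orders of $W$ at $i$ are $\ge n$, and all the orders are distinct. Hence
\[
\wt_i(W)\ge kn+\binom k2+\binom{w-k}2-\binom w2=kk' .
\]

Under (Q), put $R_i=\{q^{iN+l}:-m<l<n\}$. Over all $i$ and $l$, the exponents $iN+l$ are distinct and differ by less than $dN$. So all these points are distinct. Choose a basis of $W$ that begins with $k$ multiples of $P_i$. At $t=q^{iN+l}$, the first $k$ columns of \eqref{eq:krylov} vanish in every row $r$ with $0\le l+r<n$. There are at least $\min(w,n-l)-\max(0,-l)$ such rows. The corank at this point is therefore at least
\[
c(l)=\min(k,k'-l)-\max(0,-l).
\]
The determinant of a polynomial matrix vanishes at a point to order at least the corank there. Finally, $\max(c(l),0)$ counts the integer pairs $(\mu,\nu)\in[0,k)\times[0,k')$ with $\nu-\mu=l$. These counts sum to $kk'$. They vanish unless $-m<l<n$, because $k\le m$ and $k'\le n$.
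\end{proof}

\section{From the degree bound to expansion}
\begin{proof}[Proof of Theorem~\ref{thm:overlap}]
Put $W=V\oplus t^nU\subseteq F[t]_{<N}$, so that $w=u+v$. If $f\in U$ and $A_if\in V$, then
\[
t^nf-A_if\in W
\]
is a multiple of $P_i$. This polynomial determines $f$, since $\deg A_if<n$. Thus $W$ contains a $k_i$-dimensional space of multiples of $P_i$. By Lemma~\ref{lem:zeros}(b), the left side of \eqref{eq:overlap} is at most the number of nonzero roots of $\Theta(W)$. By Lemma~\ref{lem:degree}(b), that number is at most the right side.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:expand}]
Take $V=\sum_iA_iU$. Every $k_i$ equals $u$, and \eqref{eq:overlap} becomes (a). Part (b) follows from (a) and $v\le du$.

For (c), assume $u>0$. The dimension in question is $v$; write $v=(1+\delta)u$ with $\delta\ge0$. The number $\varepsilon_r$ is the smaller root of $(r-x)(1-x)=1$, and it is less than one. So we may assume $\delta<1$. Part (a) gives $(r-\delta)(n-v)\le n-u$. Since $u\le n-u$, we also have $n-v\ge(1-\delta)(n-u)$. Hence $(r-\delta)(1-\delta)\le1$, and $\delta\ge\varepsilon_r$.
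\end{proof}

\section{No tuple expands better}
We work with an arbitrary finite quiver, since the next section needs the same facts. Let $F$ be algebraically closed. For a representation $M$ of dimension $\alpha$ and a vector $0\le\beta\le\alpha$, let
\[
\Gr_\beta(M)\subseteq\prod_x\Gr(\beta_x,\alpha_x)
\]
be the closed set of subrepresentations of dimension $\beta$. Put
\begin{equation}\label{eq:chi}
\Delta=\sum_x\beta_x(\alpha_x-\beta_x),\qquad
E=\sum_{a:x\to y}\beta_x(\alpha_y-\beta_y),\qquad \chi=\Delta-E .
\end{equation}
The following incidence argument is standard; compare \cite{Schofield}.

\begin{lemma}\label{lem:transfer}
If $\Gr_\beta(M)$ is nonempty and has dimension at most $\chi$, then every representation of dimension $\alpha$ has a subrepresentation of dimension $\beta$.
\end{lemma}
\begin{proof}
Let $\mathcal R$ be the affine space of representations. Let $Z$ be the variety of pairs consisting of a representation and a subrepresentation of dimension $\beta$. It is a vector bundle of rank $\dim\mathcal R-E$ over the product of Grassmannians. So it is irreducible of dimension $\dim\mathcal R+\chi$. Its image $Y$ in $\mathcal R$ is closed, and every nonempty fibre has dimension at least $\dim Z-\dim Y$. The fibre over $M$ gives $\dim Y\ge\dim\mathcal R$. Hence $Y=\mathcal R$.
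\end{proof}

To bound the dimension we use the projective dimension theorem in the Segre embedding:
\begin{quote}
$(*)$ If $\Gr_\beta(M)$ is nonempty and has dimension greater than $\chi$, then any $\max(\chi+1,0)$ forms that are multilinear in the Pl\"ucker vectors have a common zero on it.
\end{quote}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
Here $\beta=(u,v)$ and $E=du(n-v)$, and $\Delta$ is as in Lemma~\ref{lem:degree}(b). The set $\Gr_\beta(M)$ is nonempty by hypothesis. Suppose that its dimension exceeds $\chi$. The coefficients of $\Theta(V\oplus t^nU)$ are bilinear in the Pl\"ucker vectors of $U$ and $V$. By $(*)$, some subrepresentation $(U,V)$ makes the coefficients of $t^j$ vanish for $e\le j\le e+\chi$.

The resulting nonzero polynomial has order at least $e+\chi+1$ at zero. By the proof of Theorem~\ref{thm:overlap}, it also has at least $E$ nonzero roots. Its degree is then at least $e+\Delta+1$, contrary to Lemma~\ref{lem:degree}(b). So the dimension is at most $\chi$, and Lemma~\ref{lem:transfer} applies.
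\end{proof}

\begin{remark}
For square matrices and $d\ge2$, the factor $d-1$ cannot be improved over any field. Suppose $\dim U=u<n$ and $A_1U+A_2U\subseteq V$ with $\dim V=u+1$. Then $A_1^{-1}V$ contains a vector outside $U$. Adjoining it to $U$ enlarges $V$ by at most one dimension. By induction, for every $u$ there is a $U$ with $\dim(A_1U+A_2U)\le u+1$. For this subspace, $\dim\sum_iA_iU\le(d-1)u+1$.
\end{remark}

\section{A general representation of every quiver}
For a general quiver we use one determinant at each vertex. The arrows are chosen so that, modulo a prime, each of them forces zeros in the determinants at its two ends.

Let the quiver have $d$ arrows. Assign integers $z_a,z_a'\in\{1,\ldots,2d\}$ to each arrow $a$, with all $2d$ of them distinct. Let $p$ be the least prime larger than $2d$ and than every $\alpha_x$. Put $M_x=\Q[t]_{<\alpha_x}$. For $a:x\to y$ and $0\le j<\alpha_x$, define
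\begin{equation}\label{eq:arrow}
M_a\bigl((t-z_a)^j\bigr)=
\begin{cases}p^j(t-z_a')^{\alpha_y-1-j},&j<\alpha_y,\\ 0,&j\ge\alpha_y.\end{cases}
\end{equation}
In monomial bases these are integer matrices, computable in polynomial time.

\subsection{One arrow modulo $p$}
Extend the $p$-adic valuation to $\overline\Q$, with $p$ of valuation one. Let $\mathcal O$ be the valuation ring. For a subspace $U\subseteq\overline\Q[t]_{<m}$, let $\overline U$ be the reduction of $U\cap\mathcal O[t]$ modulo the maximal ideal. Reduction preserves dimensions and inclusions. In any $\mathcal O$-basis of $\mathcal O[t]_{<m}$, the Pl\"ucker vector of $\overline U$ is the reduction of that of $U$, scaled to have minimum valuation zero. The powers of $t-z$ form such a basis for every integer $z$.

\begin{lemma}\label{lem:arrow}
Let $a:x\to y$ be an arrow and put $n=\alpha_y$. Suppose that $M_aU\subseteq V$, where $U$ and $V$ are subspaces over $\overline\Q$ of dimensions $u$ and $v$. Then
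\[
\wt_{z_a}(\overline U)+\wt_{z_a'}(\overline V)\ge u(n-v).
\]
\end{lemma}
\begin{proof}
Let $I$ be the set of orders of $\overline U$ at $z_a$ that are less than $n$, and let $k$ be its size. For $i\in I$, choose $b_i\in U\cap\mathcal O[t]$ whose reduction has order $i$. In the basis $(t-z_a)^j$, the $k\times k$ minors of the coefficient matrix of the $b_i$ lie in $\mathcal O$. The minor indexed by $I$ is a unit, since it is triangular after reduction.

Let $Y\subseteq V$ be spanned by the $M_ab_i$. Use the basis $g_j=(t-z_a')^{n-1-j}$ in the target. By \eqref{eq:arrow}, the Pl\"ucker coordinate of $Y$ indexed by a set $S$ has valuation at least $\Sigma S$. The one indexed by $I$ has valuation exactly $\Sigma I$. Hence $\dim Y=k$, and every nonzero Pl\"ucker coordinate $S$ of $\overline Y$ satisfies $\Sigma S\le\Sigma I$.

One such $S$ consists of the numbers $n-1-o$, where $o$ runs over the orders of $\overline Y$ at $z_a'$. These $k$ orders therefore have sum at least $k(n-1)-\Sigma I$. They are also orders of $\overline V$, whose other $v-k$ orders have sum at least $\binom{v-k}2$. The $u-k$ orders of $\overline U$ outside $I$ are distinct and at least $n$. So the sum of the two weights is at least
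\[
k(n-1)+\binom{v-k}2+(u-k)n+\binom{u-k}2-\binom u2-\binom v2
=u(n-v)+(u-k)(v-k).
\]
The last term is nonnegative, since $k\le u$ and $k\le v$.
\end{proof}

\subsection{All vertices together}
\begin{proof}[Proof of Theorem~\ref{thm:quiver}]
We show that $\Gr_\beta(M)$ is empty or has dimension at most $\chi$. Lemma~\ref{lem:transfer} then gives the nontrivial implication. Emptiness and dimension are unchanged by extension of an algebraically closed field, so we may work over $\overline\Q$.

Take $\theta f=tf'$. For a subrepresentation $(U_x)$ of dimension $\beta$, put
\[
\Omega=\prod_x\Theta(U_x).
\]
By Lemma~\ref{lem:degree}(a), its exponents lie in a fixed interval $[e,e+\Delta]$, with $\Delta$ as in \eqref{eq:chi}. Its coefficients are multilinear forms in the Pl\"ucker vectors, with integer coefficients.

Suppose that $\Gr_\beta(M)$ is nonempty and has dimension greater than $\chi$. By $(*)$, we may choose $(U_x)$ so that $\Omega$ has order at least $e+\chi+1$ at zero. Scale every Pl\"ucker vector to have minimum valuation zero, and reduce. The polynomial
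\[
\overline\Omega=\prod_x\Theta(\overline U_x)
\]
still has order at least $e+\chi+1$ at zero, and degree at most $e+\Delta$. It is nonzero by Lemma~\ref{lem:degree}, because $p>\alpha_x$ keeps each $\Theta$ diagonal.

The points $z_a,z_a'$ remain distinct and nonzero modulo $p$. By Lemmas~\ref{lem:zeros}(a) and~\ref{lem:arrow}, $\overline\Omega$ has at least $E$ roots among them, with multiplicity. Its degree is therefore at least $e+\chi+1+E=e+\Delta+1$, a contradiction.
\end{proof}

\section{Alternating forms and abelian subgroups}\label{sec:forms}
\begin{proof}[Proof of Theorem~\ref{thm:forms}]
Regard the upper limit of integration as a variable. Then $\omega_t(f,g)$ is a polynomial of degree below $2n$, and
\[
\omega_t(t^i,t^j)=\frac{j-i}{j+i}\,t^{i+j}\qquad(i\ne j).
\]
For even $u$, let $\Theta(f_0,\ldots,f_{u-1})$ be the Pfaffian of the matrix $(\omega_t(f_c,f_{c'}))$. For odd $u$, first border this matrix by a last column $(f_c(t))$ and the opposite last row. In both cases $\Theta$ is alternating and multilinear.

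For an even number of variables, Schur's identity \cite{Schur} states that
\[
\Pf\Bigl(\frac{x_j-x_i}{x_j+x_i}\Bigr)=\prod_{i<j}\frac{x_j-x_i}{x_j+x_i}.
\]
Letting the last variable tend to infinity gives the version bordered by ones. Hence $\Theta$ is diagonal, with $c_I=\prod_{i<j\in I}(j-i)/(j+i)$. By Lemma~\ref{lem:degree}(a), if $\dim U=u$ then $\Theta(U)$ has at most $u(n-u)$ nonzero roots.

Suppose that $\omega_a$ vanishes on $U$. Choose a basis with $\ord_af_c\ge c$. The polynomial $\omega_t(f_c,f_{c'})$ vanishes at $a$, and its derivative $f_cf_{c'}'-f_{c'}f_c'$ has order at least $c+c'-1$ there. Its degree is below any positive characteristic allowed, so its order at $a$ is at least $c+c'$. Each term of the Pfaffian uses each index once. Therefore $\ord_a\Theta(U)\ge\binom u2$.

If this holds for $a=1,\ldots,d$, then $d\binom u2\le u(n-u)$. For $u\ge1$ this is the stated bound.
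\end{proof}

Ol'shanskii \cite{Ol} showed by counting that there are groups of order $p^N$ whose abelian subgroups have order at most $p^{\sqrt{8N}}$. For large $p$ we can name one.

\begin{corollary}
Let $N\ge1$ and let $p>2N$ be prime. Put $d=\lceil\sqrt{2N+2}\,\rceil-2$, $n=N-d$ and $\omega=(\omega_1,\ldots,\omega_d)$. The set $\F_p[t]_{<n}\times\F_p^d$ with the product
\[
(f,z)(g,z')=\bigl(f+g,\;z+z'+\tfrac12\omega(f,g)\bigr)
\]
is a group of order $p^N$ whose abelian subgroups have order at most $p^{\sqrt{8N}}$.
\end{corollary}
\begin{proof}
Bilinearity of $\omega$ gives the group axioms. The displayed elements commute exactly when $\omega(f,g)=0$. So an abelian subgroup projects onto an isotropic subspace, of dimension $u$ say, and has order at most $p^{u+d}$. With $r=d+2$, Theorem~\ref{thm:forms} gives
\[
u+d\le\frac{2N+2}{r}+r-3<2\sqrt{2N+2}-2\le\sqrt{8N}.\qedhere
\]
\end{proof}

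\section{Relation to earlier constructions}\label{sec:prior}
Lubotzky and Zelmanov constructed dimension expanders of constant degree in characteristic zero from property~(T) \cite{LZ}. Dvir and Shpilka obtained logarithmic degree over every field \cite{DS}, and the monotone expanders of Bourgain and Yehudayoff give constant degree \cite{BY}. Over large fields, Forbes and Guruswami obtained an expansion factor of order $\sqrt d$ by tensoring and then applying a rank condenser \cite{FG}. Guruswami, Resch and Xing combined linearized polynomials with subspace designs \cite{GRX}. They obtained lossless expansion over finite fields of linear size, and expansion proportional to $d$ over fields of size $n^\delta$. The exact generic parameters are due to Reineke \cite{R1}, building on Schofield \cite{Schofield}. We know of no earlier explicit tuple that attains them. Overlaps of the kind bounded in Theorem~\ref{thm:overlap} are related to the dimension edge expansion studied in \cite{LQWWZ}.

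The root counts are not new. Under (D), they are the Pl\"ucker formula behind the theorem of Eisenbud and Harris that osculating Schubert varieties meet in the expected dimension \cite{EH1}. Guruswami and Kopparty used ordinary and folded Wronskians in this way to build subspace designs \cite{GK}; see \cite{GRSZ} for recent constructions over smaller fields. The step taken here is to read their subspaces as graphs of maps and to apply the count to $V\oplus t^nU$, where the splitting lowers the degree to exactly the number of parameters. Chatterjee, Ghosh, Gurjar, Raj and Thierauf have used subspace-design methods for matching and noncommutative rank \cite{CGGRT}. Derivations also underlie the recent hitting sets of \cite{BLMSSS}.

The arrows \eqref{eq:arrow} imitate the smoothing of a node, and Lemma~\ref{lem:arrow} is modelled on the compatibility condition for limit linear series \cite{EH2}. The quiver plays the part of the dual graph and $p$ that of the smoothing parameter. A valuation needs no quantitative smallness, which is why the entries stay short. The Pfaffian in Section~\ref{sec:forms} is related to the Wronski map of the orthogonal Grassmannian \cite{Purbhoo}. The bounds attained in that section were proved for generic or randomly chosen forms in \cite{BGH,Ol}.

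\appendix
\section{Small finite fields}\label{sec:small}
Restriction of scalars keeps the expansion factor and shortens the range of subspaces.

\begin{proposition}
Let $F$ be finite, let $|F|^s>2d\ell$, and put $n=s\ell$. There are $d$ explicit maps on $F^n$ such that every subspace $U$ of dimension $u<\ell/d$ satisfies
\[
\dim\sum_iA_iU\ge\Bigl(d-\frac{\ell}{\ell-du}\Bigr)u .
\]
\end{proposition}
\begin{proof}
Let $K/F$ have degree $s$. Take the maps given by (Q) on $K^\ell$, and regard them as $F$-linear. After extension of scalars to $K$, they act blockwise on $s$ copies of $K^\ell$. Each block is given by (Q) with a Galois conjugate of $q$, which has the same order as $q$.

Put $V=\sum_iA_iU$. For $X=U\otimes K$ or $V\otimes K$, take the vectors of $X$ whose first $j-1$ blocks vanish, and project them to block $j$. Call the resulting spaces $U_j$ and $V_j$. Their dimensions sum to $u$ and $\dim V$, respectively. The maps of block $j$ send $U_j$ into $V_j$. Apply Corollary~\ref{cor:expand}(b) in each block, use $\dim U_j\le u$, and add.
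\end{proof}

For fixed $d$ and $|F|\ge n^\delta$ one can take $s$ constant, and the factor $d-1-\varepsilon$ holds up to a constant fraction of the dimension. Over a fixed field one has $s=O(\log n)$. We do not know how to remove this logarithm.

\section*{Methodology}
This paper was written by an AI system. The proofs have not been machine-checked, and none depends on a computation.

\end{document}
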